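\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\P{\mathbb{P}}
\def\Aut{\mathsf{Aut}}
\def\GL{\mathsf{GL}}
\def\SL{\mathsf{SL}}
\def\PGL{\mathsf{PGL}}
\def\PSp{\mathsf{PSp}}
\def\SU{\mathsf{SU}}
\def\O{\mathcal{O}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\Co{\mathcal{C}}
\numberwithin{equation}{section}

\begin{document}

\title[Kazhdan groups and K\"ahler threefolds]
{Kazhdan groups acting on compact K\"ahler threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the holomorphic actions of groups with Property (T) on compact K\"ahler manifolds of dimension three. An infinite Kazhdan group of automorphisms either lies virtually in a connected group of automorphisms, or comes from affine transformations of an abelian threefold. Consequently, a Kazhdan group acts virtually with infinite image on some K\"ahler threefold if and only if it does so on $\P^3(\C)$.
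\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Property (T) and the Zimmer program}
A countable group $\Gamma$ has \textbf{Property (T)}, or is a \textbf{Kazhdan group}, if each of its isometric actions on a real Hilbert space has a fixed point. Lattices in simple Lie groups of rank at least $2$ are Kazhdan groups. So are lattices in $\mathsf{Sp}(m,1)$ for $m\geq 2$, many hyperbolic groups, and all quotients of these (see \cite{BHV}). We say that a property holds \textbf{virtually} when it holds for a subgroup of finite index.

The guiding principle of the Zimmer program is that an action of a rigid group on a manifold of small dimension should be explained by a linear representation of small dimension \cite{Zimmer:ICM}. Kazhdan groups have been part of this program from the start \cite{Zimmer:1984}, but most results concern higher rank lattices, because they rely on superrigidity. A general Kazhdan group has no ambient Lie group, its linear representations are not classified, and it need not contain $\Z^2$.

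This article solves the problem for holomorphic actions of arbitrary Kazhdan groups on compact K\"ahler threefolds.

\subsection{Automorphisms of K\"ahler manifolds}
Let $X$ be a connected compact K\"ahler manifold. Its group of automorphisms $\Aut(X)$ is a complex Lie group, with identity component $\Aut(X)^0$. By a theorem of Fujiki and Lieberman, $\Aut(X)^0$ has finite index in the stabilizer of any K\"ahler class \cite{Fujiki,Lieberman}. A subgroup of $\Aut(X)$ is therefore virtually contained in $\Aut(X)^0$ unless its image in $\GL(H^2(X,\R))$ is infinite.

Kazhdan groups act on curves through finite quotients. In dimension $2$, Cantat proved that an infinite Kazhdan group of birational transformations is conjugate to a subgroup of $\PGL_3(\C)$ \cite{Cantat:Annals}. In higher dimension, Cantat \cite{Cantat:ENS} and Cantat and Zeghib \cite{CZ} described the actions of lattices in simple Lie groups of rank at least $\dim(X)-1$. Cantat and Xie used Property (T), together with the congruence subgroup property, to study birational actions of $\SL_n(\Z)$ and related lattices \cite{CX}. On threefolds, strong constraints on automorphisms of positive entropy were obtained by Zhang \cite{Zhang} and Lesieutre \cite{Lesieutre}. To our knowledge, the case of a general Kazhdan group was open in every dimension $\geq 3$.

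\subsection{Kummer examples and the main result}
Dimension $3$ is the first in which a Kazhdan group can act with infinite image on the cohomology. Indeed, $\SL_3(\Z)$ acts on $B^3$ for every elliptic curve $B$. Finite quotients and blow-ups of finite orbits give further actions, for which we use the terminology of \cite{CZ}.

\begin{defi}
A subgroup $\Gamma\subset\Aut(X)$ is a \textbf{Kummer example} if there are a compact complex torus $A$, a finite group $F\subset\Aut(A)$, and a $\Gamma$-equivariant bimeromorphic morphism $\pi\colon X\to A/F$, such that every element of $\Gamma$ lifts to an affine automorphism of $A$.
\end{defi}

\begin{main}
Let $X$ be a connected compact K\"ahler threefold, and let $\Gamma\subset\Aut(X)$ be an infinite Kazhdan group.
\begin{enumerate}
\item If the image of $\Gamma$ in $\GL(H^2(X,\R))$ is finite, then a finite index subgroup of $\Gamma$ lies in $\Aut(X)^0$ and has infinite image in a quotient of $\Aut(X)^0$ isomorphic to $\PGL_3(\C)$, $\PSp_4(\C)$ or $\PGL_4(\C)$.
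\item If this image is infinite, then $\Gamma$ is a Kummer example. The torus $A$ is isogenous to the cube of an elliptic curve, $F$ is a cyclic group of homotheties, and $\pi$ is the blow-up of finitely many points. In particular, $X$ is projective.
\end{enumerate}
\end{main}

The threefolds that occur in assertion (1) are listed in \cite[\S 3]{CZ}. The two assertions together give an exact form of Zimmer's principle in dimension $3$.

\begin{cor}\label{cor:main}
For a Kazhdan group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item[(a)] A finite index subgroup of $\Gamma$ acts holomorphically, with infinite image, on a compact K\"ahler threefold.
\item[(b)] A finite index subgroup of $\Gamma$ has a morphism to $\PGL_4(\C)$ with infinite image.
\end{enumerate}
\end{cor}

We do not treat dimensions $\geq 4$. The proof uses that, on a threefold, the classes $c_1^2$ and $c_2$ define \emph{linear} forms on $H^{1,1}$.

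\subsection{Strategy of the proof}
Section \ref{S:2} collects what we need from Hodge theory and from Property (T). Section \ref{S:3} proves assertion (1), and shows that the only periodic subvarieties are points and projective planes.

For assertion (2) we construct a big and nef class, contract the planes on which it vanishes, and apply Yau's theorem. This scheme is due to Cantat and Zeghib \cite{CZ} in the case of lattices, and its use of nef eigenclasses goes back to Dinh and Sibony \cite{DS} and to Zhang (see \cite{Zhang}). Two steps require different arguments when superrigidity is not available.

The first is the construction of the class (\S\ref{S:4}). We start from one nef eigenclass $\theta$ with $\theta^2=0$. If no sum of classes in its orbit were big, $\Gamma$ would have an unbounded action on a real hyperbolic space.

The second is the vanishing of the canonical class (\S\ref{S:5}). This class defines an invariant quadratic form on the span of the orbit of $\theta$, and invariance alone does not force it to be zero. The difficult case is that of rationally connected threefolds. There we use Mori contractions if there is no periodic plane, and the Harder--Narasimhan filtration of the tangent sheaf if there is one.

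Section \ref{S:6} concludes the proof and identifies the torus.

\section{Hodge index theorem and Property (T)}\label{S:2}

Throughout, $X$ is a connected compact K\"ahler threefold and $W=H^{1,1}(X,\R)$. Cup products are written multiplicatively, and $H^{2,2}(X,\R)$ is identified with the dual of $W$.

\subsection{Quadratic forms}\label{par:forms}
For $u\in W$, set $Q_u(x,y)=uxy$. A class $x$ lies in the kernel of $Q_u$ exactly when $ux=0$. By the Hodge index theorem, $Q_\kappa$ has signature $(1,\dim W-1)$ for each K\"ahler class $\kappa$. We use two consequences.

First, \emph{if $a$ and $b$ are nef and not proportional, then $ab\kappa>0$.} Indeed, they lie in the same half of the closed positive cone of $Q_\kappa$ (compare \cite{DS}).

Second, \emph{if $u$ is nef, then $Q_u$ has at most one positive eigenvalue.} This remains true when $u$ is \textbf{modified nef}, that is, a limit of classes $\mu_*\kappa'$, where $\mu\colon X'\to X$ is a modification and $\kappa'$ is a K\"ahler class on $X'$. The reason is that $Q_{\mu_*\kappa'}(x,y)=Q_{\kappa'}(\mu^*x,\mu^*y)$.

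\subsection{Pseudo-effective and big classes}\label{par:big}
By Boucksom's divisorial Zariski decomposition \cite{Boucksom}, a pseudo-effective class is canonically the sum of a modified nef class and the class of an effective $\R$-divisor.

Let $\omega$ be a nef class with $\omega^3>0$. Its \textbf{null locus} is the union of the irreducible analytic subsets $V$ of positive dimension with $\int_V\omega^{\dim V}=0$.

\begin{thm}[Collins--Tosatti \cite{CT}, Boucksom \cite{Boucksom}]\label{thm:CT}
The null locus of $\omega$ is a proper analytic subset of $X$. The class $\omega$ contains a K\"ahler current with analytic singularities whose singular set is exactly the null locus.
\end{thm}

\subsection{Kazhdan groups}
Kazhdan groups are finitely generated. Property (T) passes to quotients, finite index subgroups and finite extensions. We shall use the following facts about a Kazhdan group $\Gamma$.
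\begin{enumerate}
\item[(T1)] Every virtually solvable quotient of $\Gamma$ is finite \cite{BHV}.
\item[(T2)] Every isometric action of $\Gamma$ on a real or complex hyperbolic space has a fixed point \cite{BHV}.
\item[(T3)] Every morphism $\Gamma\to\PGL_2(\C)$ has finite image \cite{Zimmer:1984,GHW}.
\end{enumerate}

\begin{lem}\label{lem:Lie}
An infinite Kazhdan subgroup of a connected complex Lie group $H$ has infinite image in some adjoint simple quotient of $H$ of rank $\geq 2$. In particular, an infinite Kazhdan subgroup of $\GL_3(\C)$ or $\PGL_3(\C)$ has Zariski dense image in $\PGL_3(\C)$.
\end{lem}

\begin{proof}
The morphism from $H$ to the product of its adjoint simple quotients has solvable kernel. The first claim thus follows from (T1) and (T3). For the second, note that the image in $\PGL_3(\C)$ is infinite by (T1), and that the simple quotients of a proper connected algebraic subgroup of $\PGL_3(\C)$ have rank $1$.
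\end{proof}

\begin{lem}\label{lem:Lorentz}
Let a Kazhdan group $\Gamma$ act linearly on a finite dimensional real vector space $V$, preserving a quadratic form $q$ with at most one positive eigenvalue. Then the image of $\Gamma$ in $\GL(V/\ker q)$ is relatively compact. In particular, if $\gamma x=\lambda x$ with $\gamma\in\Gamma$ and $\lambda>1$, then $x\in\ker q$.
\end{lem}

\begin{proof}
On $V/\ker q$, the form is either definite or of signature $(1,m)$ with $m\geq1$. In the second case, apply (T2) to the associated real hyperbolic space, whose point stabilizers are compact.
\end{proof}

\section{Connected groups and periodic analytic subsets}\label{S:3}

Let $\Gamma\subset\Aut(X)$ be an infinite Kazhdan group. A point, a subset, a class or a subsheaf is called \textbf{periodic} if it is invariant under a finite index subgroup of $\Gamma$.

\subsection{Proof of assertion (1)}\label{par:first}
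We need two facts from \cite[\S 3]{CZ} on a connected almost simple complex Lie group of rank $\geq2$ that acts faithfully on a compact complex manifold. If the manifold is a surface, it is $\P^2(\C)$. If it is a threefold, the adjoint group is $\PGL_3(\C)$, $\PSp_4(\C)$ or $\PGL_4(\C)$.

Suppose that $\Gamma$ has finite image in $\GL(H^2(X,\R))$. Then it is virtually contained in $\Aut(X)^0$, by the Fujiki--Lieberman theorem. Assertion (1) follows from Lemma \ref{lem:Lie} and the second fact, applied to a simple factor of a Levi subgroup of $\Aut(X)^0$.

\subsection{Periodic points}

\begin{lem}\label{lem:point}
A periodic analytic subset of $X$ of pure dimension $1$ or $2$ contains no periodic point.
\end{lem}

\begin{proof}
Let $p$ be fixed by a finite index subgroup $\Gamma'$. We claim that the image of $\Gamma'$ in $\GL(T_pX)$ is infinite. Otherwise, a finite index subgroup $\Gamma''$ is tangent to the identity at $p$. It is not trivial, so there is a smallest order $r\geq2$ at which one of its elements differs from the identity. The Taylor coefficients of order $r$ then define a non-zero morphism from $\Gamma''$ to a complex vector space, contradicting (T1).

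By Lemma \ref{lem:Lie}, the image of $\Gamma'$ in $\PGL(T_pX)$ is Zariski dense. Hence $\Gamma'$ cannot preserve the tangent cone of a curve or a surface through $p$.
\end{proof}

\subsection{Periodic curves and surfaces}

\begin{pro}\label{pro:periodic}
There is no periodic curve in $X$. The periodic irreducible surfaces are pairwise disjoint. Each of them is isomorphic to $\P^2(\C)$, and its stabilizer acts on it through a Zariski dense subgroup of $\PGL_3(\C)$.
\end{pro}

\begin{proof}
The automorphism group of a compact Riemann surface is either virtually abelian or equal to $\PGL_2(\C)$. By (T1) and (T3), all points of a periodic curve would be periodic. This contradicts Lemma \ref{lem:point}.

Let $S$ be a periodic irreducible surface. It contains neither periodic points nor periodic curves. So it is smooth, and it meets no other periodic irreducible surface. For the same reason, the stabilizer of $S$ has infinite image $\Gamma_S$ in $\Aut(S)$.

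By the Hodge index theorem and Lemma \ref{lem:Lorentz}, $\Gamma_S$ acts on $H^{1,1}(S,\R)$ through a relatively compact group. It therefore fixes a K\"ahler class, and is virtually contained in $\Aut(S)^0$. Lemma \ref{lem:Lie} shows that $\Aut(S)^0$ contains an almost simple group of rank $\geq 2$, so that $S\simeq\P^2(\C)$ by \S\ref{par:first}. The same lemma gives the Zariski density.
\end{proof}

\section{An invariant cone of big and nef classes}\label{S:4}

From now on, \emph{the image of $\Gamma$ in $\GL(H^2(X,\R))$ is infinite}. We fix a finite index subgroup $\Gamma_0$ whose image in $\GL(W)$ has irreducible Zariski closure.

\subsection{An eigenclass of square zero}

\begin{lem}\label{lem:theta}
There are $f\in\Gamma_0$, $\lambda>1$, and a nef class $\theta\neq0$ such that $f^*\theta=\lambda\theta$ and $\theta^2=0$.
\end{lem}

\begin{proof}
Let $\rho(g)$ be the spectral radius of $g^*$ on $W$. By duality, its spectral radius on $H^{2,2}(X,\R)$ is $\rho(g^{-1})$.

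Suppose that $\rho(g)\leq1$ for all $g\in\Gamma_0$. If $g^*\sigma=a\sigma$ for a holomorphic $2$-form $\sigma\neq 0$, then $\sigma\wedge\overline\sigma$ defines a non-zero eigenvector in $H^{2,2}(X,\R)$ with eigenvalue $|a|^2$. So all eigenvalues of $g^*$ on $H^2(X,\C)$ have modulus at most $1$. By Kronecker's theorem they are roots of unity. The finite index subgroup acting trivially on $H^2(X,\Z)$ modulo $3$ then acts by unipotent matrices, and its image is nilpotent by Kolchin's theorem. This contradicts (T1).

We can therefore choose $f\in\Gamma_0$ with $\lambda=\rho(f)>1$ and $\rho(f)\geq\rho(f^{-1})$. The Perron--Frobenius theorem for the nef cone provides $\theta$. If $\theta^2$ were non-zero, we would get $\lambda^2\leq\rho(f^{-1})\leq\lambda$.
\end{proof}

\subsection{The orbit of $\theta$}
Let $\Theta=\{g^*\theta\mid g\in\Gamma_0\}$, and let $E\subset W$ be its linear span. Every element of $\Theta$ is nef and has square zero. Moreover, in any finite index subgroup of $\Gamma$ there is an automorphism that multiplies it by a number larger than $1$.

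\begin{pro}\label{pro:E}
The following properties hold.
\begin{enumerate}
\item Every periodic linear form on $E$ is zero.
\item If $P$ is a periodic modified nef class, then $Px=0$ for all $x\in E$.
\item The set $\Theta$ is not contained in a finite union of proper subspaces of $E$.
\item There are $\theta',\theta''\in\Theta$ with $\theta\theta'\theta''>0$. In particular, $\dim E\geq3$.
\end{enumerate}
\end{pro}

\begin{proof}
Property (1) follows from the remark that precedes the statement. Property (2) follows from the same remark and Lemma \ref{lem:Lorentz}, applied to $Q_P$. Property (3) holds because the Zariski closure of $\Theta$ is irreducible and spans $E$.

Suppose that (4) fails. By invariance, all triple products vanish on $E$. For $a\in\Theta$, the space $E$ is then totally isotropic for $Q_a$. Since $Q_a$ has at most one positive eigenvalue, the subspace $aE\subset H^{2,2}(X,\R)$ has dimension at most $1$.

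The set $\Theta$ is not contained in a line, because $\Gamma_0$ has no real character with infinite image. If $a,b\in\Theta$ are not proportional, then $ab\neq0$ by \S\ref{par:forms}, and so $aE=\R\, ab=bE$. Hence all products of two elements of $E$ lie on one line $\R\alpha$, and we may assume that $\alpha\kappa=1$ for some K\"ahler class $\kappa$. Thus
\[
xy=Q_\kappa(x,y)\,\alpha\qquad\text{for all }x,y\in E.
\]
The line $\R\alpha$ is invariant, so $\alpha$ is periodic by (T1). Therefore the restriction of $Q_\kappa$ to $E$ is periodic, and Lemma \ref{lem:Lorentz} puts $\theta$ in its kernel. This is absurd, since $\theta b\kappa>0$ for any $b\in\Theta$ that is not proportional to $\theta$.

Finally, three classes of square zero whose product is non-zero are linearly independent.
\end{proof}

Let $\Co$ be the interior, in $E$, of the convex cone generated by $\Theta$. It is $\Gamma_0$-invariant, and its elements are positive linear combinations of elements of $\Theta$. For $\omega\in\Co$ and small $\delta>0$, the class $\omega-\delta(\theta+\theta'+\theta'')$ is nef. Hence
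\begin{equation}\label{eq:positive}
\omega^3>0\quad\text{and}\quad\theta\omega^2>0\qquad\text{for all }\omega\in\Co.
\end{equation}

\subsection{Contraction of the null locus}\label{par:contraction}
If $\omega,\omega'\in\Co$, then $\omega-\delta\omega'$ is nef for small $\delta>0$. So all classes in $\Co$ have the same null locus $Z$. It is $\Gamma_0$-invariant, and by Theorem \ref{thm:CT} and Proposition \ref{pro:periodic} it is a finite disjoint union of planes $S_i$, possibly empty.

Conversely, let $S$ be a periodic plane. The degree on a line of $S$ is a periodic linear form, so every class of $E$ restricts to zero on $S$. Thus $Z$ is the union of \emph{all} periodic surfaces. In particular, it is $\Gamma$-invariant.

\begin{pro}\label{pro:Y}
The normal bundle of $S_i$ is $\O(-k_i)$ for some $k_i\geq1$. There is a $\Gamma$-equivariant morphism $\pi\colon X\to Y$ that contracts each $S_i$ to a point $q_i$ and is an isomorphism elsewhere. The germ $(Y,q_i)$ is the quotient of $(\C^3,0)$ by the scalar action of the $k_i$-th roots of unity. Every $\omega\in\Co$ is the pull-back of the class of an orbifold K\"ahler form on $Y$.
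\end{pro}

\begin{proof}
Let $T$ be the current in $\omega$ given by Theorem \ref{thm:CT}, and let $c_i>0$ be its generic Lelong number along $S_i$. The current $T-c_i[S_i]$ restricts to a K\"ahler current on $S_i$, with class $-c_i[S_i]|_{S_i}$. Hence the normal bundle is negative.

The groups $H^1(\P^2,\O(m))$ and $H^1(\P^2,T_{\P^2}(m))$ vanish for $m\geq1$. By Grauert's theorem \cite{Grauert}, a neighborhood of $S_i$ is then isomorphic to a neighborhood of the zero section of $\O(-k_i)$. This gives $\pi$ and the local form of $Y$.

On a small tubular neighborhood of $S_i$ the class $\omega$ vanishes, and $T=dd^c\varphi$. The function $\varphi$ is smooth and strictly plurisubharmonic off $S_i$, and tends to $-\infty$ along $S_i$. In the orbifold chart at $q_i$, replace $\varphi$ by a regularized maximum of $\varphi$ and $|z|^2-N$, with $N$ large. This produces an orbifold K\"ahler form in the required class.
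\end{proof}

We identify $H^{1,1}(Y,\R)$ with the space $W_0\subset W$ of classes that restrict to zero on every $S_i$. Then $E\subset W_0$ and $W=W_0\oplus\bigoplus_i\R[S_i]$. The Hodge index theorem holds on K\"ahler orbifolds. So, for $\omega\in\Co$, the form $Q_\omega$ is non-degenerate on $W_0$, with exactly one positive eigenvalue.

\begin{lem}\label{lem:zero}
Let $\omega\in\Co$.
\begin{enumerate}
\item If $D\in W$ is periodic and pseudo-effective, then $D\omega^2=0$.
\item If $y\in W_0$ is periodic, then $y^2\omega=0$. If moreover $y\omega^2=0$, then $y=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Both parts of the divisorial Zariski decomposition of $D$ are periodic. The divisorial part is supported on $Z$, where $\omega$ restricts to zero, and Proposition \ref{pro:E}(2) applies to the modified nef part. This proves (1). The linear form $x\mapsto y^2x$ is periodic, so it vanishes on $E$. The Hodge index theorem then gives (2).
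\end{proof}

\section{The canonical class}\label{S:5}

Let $u\in W_0$ be the canonical class of $Y$. It is $\Gamma$-invariant, and differs from the class of $K_X$ by a combination of the $[S_i]$. The aim of this section is the following statement.

\begin{thm}\label{thm:K}
The class $u$ is zero.
\end{thm}

We argue by contradiction and assume $u\neq0$. By Lemma \ref{lem:zero}(2),
\begin{equation}\label{eq:contra}
u^2\omega=0\quad\text{and}\quad K_X\omega^2=u\omega^2\neq0\qquad\text{for all }\omega\in\Co.
\end{equation}

\subsection{Reduction to rationally connected threefolds}
By Lemma \ref{lem:zero}(1), $K_X$ is not pseudo-effective. A compact K\"ahler threefold with this property is uniruled \cite{BDPP,Brunella}.

Let $V$ be a general fiber of the rational quotient of $X$ \cite{Campana:app}. It has positive dimension and is not contained in $Z$, so that $\int_V\omega^{\dim V}>0$. Its class is $\Gamma$-invariant, because the rational quotient is canonical. Proposition \ref{pro:E}(1) excludes $\dim V=1$, and Lemma \ref{lem:zero}(1) excludes $\dim V=2$.

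Hence $X$ is rationally connected, and $H^{2,0}(X)=0$. It follows that $X$ and $Y$ are projective, that $W$ and $W_0$ are their real N\'eron--Severi spaces, and that the classes of $\Co$ are ample on $Y$.

\subsection{The case without periodic planes}
Assume that $Z$ is empty, so that $\omega\in\Co$ is ample on $X$. Since $K_X$ is not nef, there is an extremal contraction $\phi\colon X\to X'$. We use Mori's classification \cite{Mori}.

Suppose that $\phi$ is birational. Its exceptional locus is a prime divisor $D$, which is either contracted to a point or a $\P^1$-bundle over a curve. In both cases, the restrictions to $D$ of the classes of $X$ span a space of dimension at most $2$ modulo numerical equivalence. So $Q_D$ has rank at most $2$. Its restriction to $E$ is non-zero, because $D\omega^2>0$. The isotropic vectors of $Q_D$ in $E$ thus lie in a union of at most two proper subspaces. All elements of $\Theta$ are isotropic, and this contradicts Proposition \ref{pro:E}(3).

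Suppose now that $\dim X'<3$. The Picard number of $X'$ is $\dim W-1\geq2$, so $X'$ is a surface. The cubic form $x\mapsto x^3$ vanishes on the hyperplane of classes pulled back from $X'$. Hence it is divisible by the linear form $x\mapsto x\cdot\ell$, where $\ell$ is a general fiber of $\phi$. A non-zero cubic form has at most three linear factors up to scale. So the line spanned by $[\ell]$ is periodic, and then $[\ell]$ is periodic by (T1). Proposition \ref{pro:E}(1) gives $\omega\cdot\ell=0$, which is absurd.

In the rest of this section, \emph{$Z$ is not empty}.

\subsection{Subsheaves of the tangent sheaf}
Let $T_Y$ be the tangent sheaf of $Y$.

\begin{lem}\label{lem:v}
There is a choice of sign $v=\pm u$ such that
\[
v\omega^2>0\quad\text{and}\quad c_1(\F)\,v\omega\leq0
\]
for every $\omega\in\Co$ and every subsheaf $\F\subset T_Y$.
\end{lem}

\begin{proof}
Let $V$ be the quotient of $W_0$ by the kernel of $Q_\theta|_{W_0}$. By \eqref{eq:positive}, $Q_\theta$ has exactly one positive eigenvalue on $V$. The image $\overline u$ of $u$ in $V$ is non-zero. Otherwise $u\theta x=0$ for all $x\in E$, and by invariance $Q_u$ would vanish on $E$, contradicting \eqref{eq:contra}.

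Since $f^*\theta=\lambda\theta$, the map $\sqrt\lambda\,f^*$ is an isometry of $V$, and it multiplies $\overline u$ by $\sqrt\lambda>1$. It is therefore loxodromic. This means that $V=\R\overline u\oplus\R w\oplus V'$, where $\overline u$ and $w$ are isotropic, $w$ has eigenvalue $1/\sqrt\lambda$, and the orthogonal complement $V'$ of these two vectors is negative definite.

Fix $\omega_0\in\Co$. As $Q_\theta(\omega_0,\omega_0)>0$, the coordinate $c$ of $\omega_0$ along $\overline u$ is non-zero. Moreover, $(f^*)^n\omega_0$ tends to $c\overline u$ in $V$. In other words,
\[
\theta\cdot(f^*)^n\omega_0\longrightarrow c\,u\theta
\]
as linear forms on $W_0$. Set $v=\mathrm{sign}(c)\,u$. Then $v\theta$ is a non-zero limit of products of two nef classes. So it is non-negative on effective divisors of $Y$, and positive on ample classes.

Embed $T_Y$ into $\O_Y(H)^{\oplus N}$ for some ample divisor $H$. If $\F\subset T_Y$ has rank $r$, then $rH-c_1(\F)$ is effective, and so $c_1(\F)v\theta\leq 3Hv\theta$. Applied to $(f^n)_*\F$, this bound reads
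\[
\lambda^n\,c_1(\F)v\theta\leq 3Hv\theta\qquad\text{for all }n\geq 0.
\]
Hence $c_1(\F)v\theta\leq0$. By invariance, these properties hold for every element of $\Theta$ in place of $\theta$. The lemma follows by taking positive combinations.
\end{proof}

\begin{lem}\label{lem:nofol}
The sheaf $T_Y$ has no periodic saturated subsheaf of rank $1$ or $2$.
\end{lem}

\begin{proof}
Let $\F$ be such a subsheaf. In the orbifold chart $(\C^3,0)$ at $q_i$, it is generated by a vector field if it has rank $1$, and it is the kernel of a $1$-form if it has rank $2$. We choose this field or form to have no zeros in codimension $1$. It is then unique up to a unit.

The automorphisms that fix $q_i$ lift to germs of biholomorphisms of $(\C^3,0)$, and the derivatives of the lifts induce their action on $S_i=\P(\C^3)$. By Proposition \ref{pro:periodic}, the homogeneous part of lowest degree of our field or form therefore spans a $\GL_3(\C)$-invariant line in
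\[
\mathrm{Sym}^d(\C^3)^*\otimes\C^3\qquad\text{or}\qquad\mathrm{Sym}^d(\C^3)^*\otimes(\C^3)^*.
\]
By Schur's lemma, the only such line is spanned by the radial vector field.

So $\F$ has rank $1$, and near $q_i$ it is generated by a field $\xi$ whose leading term is radial. After averaging, $\xi$ is invariant under the $k_i$-th roots of unity. Use the coordinates $t=z_1^{k_i}$, $y_2=z_2/z_1$, $y_3=z_3/z_1$ on $X$. Then $\xi/t$ is the sum of $k_i\partial_t$ and a holomorphic combination of $t\partial_t$, $\partial_{y_2}$ and $\partial_{y_3}$. Thus $\F$ induces a periodic foliation by curves of $X$, which is regular along each $S_i$ and transverse to it. Its canonical bundle $K_\F$ restricts to the conormal bundle of $S_i$. Consequently,
\[
c_1(K_\F)=y-\sum_i[S_i]
\]
for some periodic class $y\in W_0$.

If $K_\F$ is pseudo-effective, Lemma \ref{lem:zero} gives $y=0$. Then $-\sum_i[S_i]$ is pseudo-effective, which is impossible because $Z\neq\emptyset$. If $K_\F$ is not pseudo-effective, the closures of the leaves are rational curves \cite{Brunella}. The class of a general leaf is then periodic and has positive degree with respect to $\omega\in\Co$. This contradicts Proposition \ref{pro:E}(1).
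\end{proof}

\subsection{Stability}\label{par:stab}
The variety $Y$ is projective, $\Q$-factorial and klt. For a torsion-free sheaf $\G$ of rank $r$ on $Y$ and an ample real class $h$, the slope of $\G$ is $c_1(\G)h^2/r$. Harder--Narasimhan and Jordan--H\"older filtrations exist for this slope, and stability is an open condition on $h$ \cite[\S\S 2--3]{GKP1}.

Set $\Delta(\G)=2rc_2(\G)-(r-1)c_1(\G)^2$. The singularities of $Y$ are isolated, so $\Delta(\G)h$ can be computed on $X$, or on a general hyperplane section when $h$ is rational. It depends linearly on $h$. For rational $h$, Bogomolov's inequality says that $\Delta(\G)h\geq0$ when $\G$ is $h$-semistable \cite{HL}. By openness, the same inequality holds for real $h$ when $\G$ is $h$-stable.

We also need the equality case for the tangent sheaf, which we state in dimension $3$.

\begin{thm}[Greb--Kebekus--Peternell \cite{GKP2}]\label{thm:GKP}
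Let $Y$ be a projective klt threefold, and let $h$ be an ample divisor. If $T_Y$ is $h$-semistable and $\Delta(T_Y)h=0$, with orbifold Chern classes, then $Y$ is the quotient of an abelian threefold by a finite group acting freely in codimension $1$. In particular, $K_Y$ is numerically trivial.
\end{thm}

\subsection{End of the proof of Theorem \ref{thm:K}}
The following computation is modeled on Miyaoka's proof of the pseudo-effectivity of $c_2$ \cite{Miyaoka}, with Lemma \ref{lem:v} in place of generic semipositivity.

Fix $\omega\in\Co$ and write $\langle x,y\rangle=xy\omega$ for $x,y\in W_0$. Refine the Harder--Narasimhan filtration of $T_Y$ into a filtration
\[
0=\F_0\subset\F_1\subset\dots\subset\F_m=T_Y
\]
whose quotients $\G_j$ are torsion-free and $\omega$-stable, with non-increasing slopes. Let $r_j$ be the rank of $\G_j$, and set
\[
x_j=\frac{c_1(\G_j)}{r_j}-\frac{c_1(T_Y)}{3},\qquad\text{so that}\qquad\sum_j r_jx_j=0 .
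\]
The linear form $\Delta(T_Y)$ is invariant, so $\Delta(T_Y)\omega=0$ by Proposition \ref{pro:E}(1). The additivity of the Chern character and Bogomolov's inequality then give
\begin{equation}\label{eq:BG}
\sum_j r_j\langle x_j,x_j\rangle=\sum_j\frac{\Delta(\G_j)\omega}{r_j}-\frac{\Delta(T_Y)\omega}{3}\geq0 .
\end{equation}

Rescale $v$ so that $\langle v,\omega\rangle=1$, and recall that $\langle v,v\rangle=0$. The orthogonal complement of $v$ and $\omega$ in $W_0$ is negative definite. Let $z_j$ be the projection of $x_j$ onto it, and set $p_j=\langle x_j,\omega\rangle$ and $s_j=\langle x_j,v\rangle$. Then
\begin{equation}\label{eq:dec}
\begin{aligned}
x_j&=s_j\omega+(p_j-s_j\omega^3)v+z_j,\\
\langle x_j,x_j\rangle&=2p_js_j-s_j^2\,\omega^3+\langle z_j,z_j\rangle .
\end{aligned}
\end{equation}
Since $c_1(T_Y)=-u$ is orthogonal to $v$, the partial sums
\[
\sigma_l=\sum_{j\leq l}r_js_j=\langle c_1(\F_l),v\rangle
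\]
are non-positive by Lemma \ref{lem:v}, and $\sigma_m=0$. As $p_1\geq\dots\geq p_m$, summation by parts gives
\[
\sum_j r_jp_js_j=\sum_{l<m}(p_l-p_{l+1})\sigma_l\leq0 .
\]
Comparing with \eqref{eq:BG} and \eqref{eq:dec}, we obtain $s_j=0$ and $z_j=0$. Thus
\begin{equation}\label{eq:prop}
x_j=p_jv\qquad\text{for all }j.
\end{equation}

Suppose first that $T_Y$ is $\omega$-semistable for some $\omega\in\Co$. Then all $p_j$ vanish, and so do all $x_j$. For every rational class $h$ close to $\omega$, the sheaves $\G_j$ are $h$-stable and have the same slope. Hence $T_Y$ is $h$-semistable and $\Delta(T_Y)h\geq0$. A linear form that vanishes at $\omega$ and is non-negative near $\omega$ is zero. So $\Delta(T_Y)h=0$, and Theorem \ref{thm:GKP} gives $u=0$, a contradiction.

Suppose now that $T_Y$ is unstable for every $\omega\in\Co$, and let $\F_\omega$ be its maximal destabilizing subsheaf. Return to the normalization $v=\pm u$. By \eqref{eq:prop},
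\[
\frac{c_1(\F_\omega)}{\operatorname{rk}\F_\omega}=\frac{c_1(T_Y)}{3}+t_\omega v
\]
for some real number $t_\omega$. Let $\omega'$ be another class in $\Co$. We have $v\omega'^2>0$, and $\F_{\omega'}$ has maximal $\omega'$-slope, so $t_\omega\leq t_{\omega'}$. By symmetry, $t_\omega=t_{\omega'}$. Therefore $\F_\omega$ also has maximal $\omega'$-slope, and $\F_\omega\subset\F_{\omega'}$. By symmetry again, the two subsheaves coincide.

So $\F_\omega$ does not depend on $\omega$. Since $\Co$ is $\Gamma_0$-invariant, $\F_\omega$ is periodic, and this contradicts Lemma \ref{lem:nofol}. Theorem \ref{thm:K} is proved. \qed

\section{Flat metrics and Kummer examples}\label{S:6}

\subsection{The torus}
Let $\omega\in\Co$. By Theorem \ref{thm:K} and Yau's theorem for orbifolds (see \cite{Campana:orb}), the class $\omega$ contains a Ricci-flat orbifold K\"ahler metric on $Y$. For such a metric, $c_2(Y)\omega$ is a positive multiple of the squared $L^2$-norm of the curvature tensor. But $c_2(Y)$ is an invariant linear form, so it vanishes on $E$. Hence the metric is flat.

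A compact flat orbifold is the quotient of Euclidean space by a crystallographic group. Thus $Y=\C^3/\Pi$, where $\Pi$ acts by holomorphic isometries, and acts freely outside a discrete set. Let $\Lambda\subset\Pi$ be the lattice of translations, which is a characteristic subgroup by Bieberbach's theorem. With $A=\C^3/\Lambda$ and $F=\Pi/\Lambda$, we have $Y=A/F$.

The universal cover of the smooth locus of $Y$ is the complement of a discrete set in $\C^3$. Each element of $\Gamma$ lifts to this cover, and then to $\C^3$ by Hartogs' theorem. The lift normalizes $\Pi$, hence $\Lambda$. It therefore induces an automorphism of $A$, which is necessarily affine. This proves that $\Gamma$ is a Kummer example.

\subsection{End of the proof of the Main Theorem}\label{par:end}
The group of all lifts to $A$ is a finite extension of $\Gamma$, so it is an infinite Kazhdan group. Its linear part $L\subset\GL_3(\C)$ is infinite by (T1), and has Zariski dense image in $\PGL_3(\C)$ by Lemma \ref{lem:Lie}.

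The group $F$ embeds into $L$ as a finite normal subgroup. It is centralized by a finite index subgroup of $L$, so its linear part consists of scalars. Thus $F$ is a cyclic group of homotheties. By Proposition \ref{pro:Y}, $\pi$ is the blow-up of the points $q_i$.

By (T1), a finite index subgroup $L_0$ of $L$ lies in $\SL_3(\C)$. Let $G$ be its real Zariski closure. The Lie algebra of $G$ spans $\mathfrak{sl}_3(\C)$ over $\C$, so it is either $\mathfrak{sl}_3(\C)$ or one of its real forms. The group $L_0$ is infinite, and it is discrete because it preserves $\Lambda$. This excludes $\SU(3)$, and (T2) excludes $\SU(2,1)$. So $G$ is locally isomorphic to $\SL_3(\R)$ or $\SL_3(\C)$.

The group $G$ is defined over $\Q$ with respect to $\Lambda$. By the theorem of Borel and Harish-Chandra, the stabilizer of $\Lambda$ in $G$ is a lattice. Tori that carry an action of such a lattice are classified in \cite{CZ}; in dimension $3$, they are isogenous to the cube of an elliptic curve. Hence $A$, $Y$ and $X$ are projective. This completes the proof of assertion (2). \qed

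\subsection{Proof of Corollary \ref{cor:main}}
Condition (b) gives an action on $\P^3(\C)$, so it implies (a).

Assume (a), and apply the Main Theorem to the image of the action. In case (1), a finite index subgroup of $\Gamma$ has infinite image in $\PGL_3(\C)$, in $\PGL_4(\C)$, or in $\PSp_4(\C)\subset\PGL_4(\C)$. In case (2), the linear parts of the lifts define a morphism to $\PGL_3(\C)$ with infinite image, by \S\ref{par:end}.

It remains to pass from $\PGL_3(\C)$ to $\PGL_4(\C)$. The preimage in $\SL_3(\C)$ of a finitely generated subgroup of $\PGL_3(\C)$ is virtually torsion-free, by Selberg's lemma. So this subgroup virtually lifts to $\SL_3(\C)$, which embeds into $\PGL_4(\C)$. This proves (b). \qed

\end{document}
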